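\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,total={6in,9in}]{geometry}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Non-unique tangent maps at infinity]{Non-Uniqueness of Tangent Maps at Infinity for Energy Minimizing Maps into Analytic Manifolds}
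\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a closed real-analytic Riemannian manifold $N$ and, for every $n\ge9$, an energy minimizing map from $\R^n$ to $N$ which has bounded energy ratios and a continuum of tangent maps at infinity. The same construction shows that the densities of singular points of energy minimizing maps into $N$ do not form a discrete set. In particular, the \L{}ojasiewicz--Simon inequality does not extend to minimizing tangent maps with non-isolated singularities.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Energy minimizing maps and their tangent maps}
Let $N$ be a closed Riemannian manifold and let $\Omega\subset\R^n$ be open.

\begin{dfn}
A map $u\in W^{1,2}_{loc}(\Omega,N)$ is \textbf{energy minimizing} if, on every ball $B\Subset\Omega$, it has least Dirichlet energy among all the maps in $W^{1,2}(B,N)$ with the same trace. A $0$-homogeneous energy minimizing map on $\R^n$ is a \textbf{minimizing cone}.
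\end{dfn}

We use two classical facts about such maps (see \cite{SU,Lu,Si96}).
\begin{enumerate}
\item The energy ratio $\Theta(u,p,r):=r^{2-n}\int_{B_r(p)}|\nabla u|^2$ satisfies
\begin{equation}\label{mono}
\partial_r\Theta(u,p,r)=2r^{2-n}\int_{\partial B_r(p)}|\partial_ru|^2\qquad\text{for a.e. }r.
\end{equation}
\item A sequence of energy minimizing maps with locally bounded energies has a subsequence which converges strongly in $W^{1,2}_{loc}$ to an energy minimizing map.
\end{enumerate}
It follows that, as $r\to0$, the maps $u(p+r\,\cdot)$ subconverge to minimizing cones, the \textbf{tangent maps} of $u$ at $p$. If $\Omega=\R^n$ and $\sup_r\Theta(u,0,r)<\infty$, the same holds as $r\to\infty$, and the limits are the \textbf{tangent maps at infinity}. The constant energy ratio of a cone $\cc$ at the origin is its \textbf{density} $\Theta(\cc)$.

\subsection{Main results and previous literature}
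For smooth targets, tangent maps can depend on the sequence of radii, as White showed \cite{Wh} (see also \cite{Hi}). Two kinds of structure are known to prevent this. One is complex geometry. Caniato and Rivi\`ere \cite{CR} proved uniqueness at every point for weakly holomorphic, locally approximable maps into projective varieties, however singular the tangent map may be (see \cite{Ca} for further developments). The other is analyticity. If $N$ is real-analytic and one tangent map is smooth away from the origin, uniqueness follows from Simon's infinite-dimensional \L{}ojasiewicz inequality \cite{Si83}. The basic question left by \cite{Si83} is whether minimality and analyticity suffice without this smoothness assumption. We show that at infinity they do not.

\begin{thm}\label{main}
There is a closed real-analytic Riemannian manifold $N$ with the following property. For every $n\ge9$ there exists an energy minimizing map $u:\R^n\to N$ with
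\[
\sup_{r>0}\,r^{2-n}\int_{B_r}|\nabla u|^2<\infty
\]
which has a continuum of tangent maps at infinity with pairwise disjoint images.
\end{thm}

For $n=9$ these tangent maps are explicit and are smooth outside a $2$-plane. Caniato and Parise \cite{CP} derive uniqueness at infinity for minimizers into analytic targets from a symmetric log-epiperimetric inequality. That inequality is based at a smooth harmonic map of the sphere, and Theorem \ref{main} shows that this restriction is essential. For minimal hypersurfaces, uniqueness is known for some particular cones with non-isolated singularities, both at points and at infinity \cite{Sz,HZ}.

Our second result concerns interior singular points.

\begin{thm}\label{dens}
Let $N$ be as in Theorem \ref{main} and let $n\ge9$. There are minimizing cones $\cc_j,\cc_\infty:\R^n\to N$ such that $\cc_j\to\cc_\infty$ strongly in $W^{1,2}(\Sp^{n-1})$ and
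\[
\Theta(\cc_1)<\Theta(\cc_2)<\dots<\Theta(\cc_\infty).
\]
\end{thm}

The $\cc_j$ are critical points of the energy on $\Sp^{n-1}$. Hence no \L{}ojasiewicz inequality, with any exponent or modulus, holds in a $W^{1,2}$-neighbourhood of $\cc_\infty$. By contrast, the densities of minimizing cones which depend on three variables are discrete when $N$ is analytic, and this is an ingredient of Simon's rectifiability theorem \cite{Si95}. For the related conjecture of Simon and Lin on harmonic $2$-spheres, see \cite{Ru}. Without minimality, accumulation of densities was known: the harmonic self-maps of $\Sp^k$, $3\le k\le6$, found by Bizo\'n and Chmaj \cite{BC} converge to the equator map. Those examples come from oscillation around an unstable cone, a mechanism which is not available to minimizers.

\subsection{Key ideas to get around analyticity}
White's target is a warped product whose warping function has a valley spiralling infinitely often. No analytic function on a compact manifold has such a valley. We produce one in the energy of maps on the sphere, by making the map remember the real lift of an angle $\theta$ of the target.

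We start from a family of cones, parametrized by $\theta$, whose links are singular along a circle. A deformation of amplitude $\rho$ opens a tube of width $\eps\approx\rho^{3/7}$ around this circle. Inside the tube the map has to stay near a two-dimensional torus $\X_\theta$, so it traces a loop in $\X_\theta$. The picture resembles the superconducting strings of \cite{Wi}. The tori form a bundle over the circle with hyperbolic monodromy, and the least energy of a loop in a suitable class is a multiple of $\cosh2\theta$. Completing a square in the manner of \cite{Bo}, we cancel all larger contributions. Up to constant factors, the excess energy of the link is then
\begin{equation}\label{heur}
\rho^3\Big(\cosh2\theta-\kappa\log\frac1\rho\Big),
\end{equation}
where $\kappa>0$ is a parameter of the metric. This function has a valley which rises to the level $0$ as $\theta\to\infty$.

A minimizer is not constrained by homotopy, so we must prove that the loop does not unwind. Unwinding requires a vortex, which costs at least $c\rho^3\log(1/\rho)$ (Section 4). Monotonicity shows that at most $C\kappa\rho^3\log(1/\rho)$ is available (Section 3), and we take $\kappa$ small. In Section 5 we show by comparison that a minimizer can neither stop in the valley nor travel far from its bottom. The entire map is obtained in Section 6 as a limit of minimizers which start further and further up the valley. Formula \eqref{heur} is only a guide and is not used in the proofs.

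\subsection{Final comments and open problems}
We do not settle the uniqueness of tangent maps at interior points. The valley of \eqref{heur} reaches its limiting level from below, so by monotonicity it can be followed to its end only as $r\to\infty$. It would be very interesting to know whether densities of minimizing cones into an analytic target can accumulate from above. We also do not know the least dimension in which our theorems hold, or whether they have analogues for area minimizing currents.

\section{The target manifold and the monotonicity formula}

It suffices to treat $n=9$. Adding dummy variables preserves minimality, by Fubini's theorem, and multiplies densities by a fixed constant.

We write $X=(x,w)\in\R^7\times\R^2$ and $\A:=\{x=0\}$. A map is \textbf{invariant} if it depends on $x$ only through $|x|$. On $\Sigma:=\Sp^8$ we set $s=|x|$ and $w=\sqrt{1-s^2}\,e^{i\psi}$. We divide the volume measures of $\R^9$ and $\Sigma$ by $|\Sp^6|$, so that for invariant $v$
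\[
\int_\Sigma v=\oint\int_0^1v\,s^6\,ds,\qquad|\nabla v|^2=(1-s^2)|\partial_sv|^2+\frac{|\partial_\psi v|^2}{1-s^2},
\]
where $\oint$ stands for $\int_0^{2\pi}d\psi$. Integrals without a domain are over $\Sigma$. The norms of $L^2(\Sigma)$ and $W^{1,2}(\Sigma)$ are $\|\cdot\|$ and $\|\cdot\|_1$. On $\Sigma$ we have
\begin{equation}\label{logs}
|\nabla\log s|^2=s^{-2}-1,\qquad\Delta\log s=5s^{-2}-7.
\end{equation}
Expanding $\int|\nabla v+\frac52v\nabla\log s|^2\ge0$ gives Hardy's inequality
\begin{equation}\label{hardy}
\tfrac{25}4\|v/s\|^2\le\|\nabla v\|^2+12\|v\|^2.
\end{equation}

Put $\gamma:=7/3$, $\tau:=\log(3+2\sqrt2)$, $\eta_0:=10^{-6}$ and $\bar g_\theta:=e^{2\theta}dy_1^2+e^{-2\theta}dy_2^2$. The next lemma is proved in Appendix A.

\begin{lem}\label{bundle}
There exist $d\ge8$, $\ell>0$, a lattice $\Gamma\subset\R^2$ containing $2\pi(\ell,\ell)$, a smooth map $\iota:\R\times\R^2/\Gamma\to\Sp^{d-1}$ and a map $G:\R\times\R^d\to\R^{d-3}$ such that:
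\begin{enumerate}
\item $G(\theta,z)$ is a polynomial in $z$ whose coefficients are $\tau$-periodic trigonometric polynomials, and $0$ is a regular value of its restriction to $\R\times\Sp^{d-1}$;
\item $(\theta,y)\mapsto(\theta,\iota(\theta,y))$ is a diffeomorphism onto a connected component $\X$ of $\Y:=G^{-1}(0)\cap(\R\times\Sp^{d-1})$;
\item $\iota(\theta+\tau,e^{-\tau}y_1,e^\tau y_2)=\iota(\theta,y)$;
\item the metric $g_\theta$ induced by $\iota(\theta,\cdot)$ satisfies $|g_\theta-\bar g_\theta|\le\eta_0\bar g_\theta$ and $|\partial_\theta g_\theta-\partial_\theta\bar g_\theta|\le\eta_0\bar g_\theta$ as quadratic forms.
\end{enumerate}
\end{lem}

We denote by $\X_\theta$ the image of $\iota(\theta,\cdot)$. By (3), all geometric bounds on $\X_\theta$ and on the field $\partial_\theta\iota$ along it are uniform in $\theta$.

Let $q=(\theta,a,z)\in\R\times\R\times\R^d$ and fix an integer $k>d+\deg G$. Define the analytic functions
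\begin{align*}
\Phi(a)&:=\sin^2a\,(\sin^4a+\cos^4a)^{-1/2},\\
S_0(q)&:=\tfrac\gamma2\sin^2a+\gamma\big(|z|^2-\tfrac12|z|^4\big),\\
Q_0(q)&:=\big(|z|^2-\Phi(a)^2\big)^2+\big(|z|^2-\Phi(a)^2\big)^{2k}+\big|\Phi(a)^kG\big(\theta,z/\Phi(a)\big)\big|^2.
\end{align*}
Thus $Q_0(\theta,a,\Phi(a)\xi)=0$ whenever $(\theta,\xi)\in\Y$. Let $\Cu:=[-2,2]^d$ and let $\T$ be the flat torus $\R/\tau\Z\times\R/2\pi\Z\times(\R/8\Z)^d$.

\begin{lem}
There are real-analytic functions $S,Q$ on $\T$, invariant under the reflections of $z$ in the faces of $\Cu$, such that on $\R^2\times\Cu$ we have $Q=A_1Q_0$ and $S=S_0+A_2Q_0$, with $A_1>0$ and $A_2$ analytic.
\end{lem}
\begin{proof}
We use inverse distance weighting, as in \cite{Sh}. Let $g$ run over the group generated by the reflections and set
\[
Q:=\Big(\sum_g\frac1{Q_0\circ g}\Big)^{-1},\qquad S:=Q\sum_g\frac{S_0\circ g}{Q_0\circ g}.
\]
The zeros of $Q_0$ lie in $\{|z|\le1\}$, its leading term in $z$ is $|z|^{4k}$, and $4k>d+4$. So the two sums over $g\ne\mathrm{id}$ converge normally in a complex neighbourhood of $\R^2\times\Cu$. Call them $I_1$ and $I_2$; on real points $I_1>0$. Then $Q=Q_0/(1+I_1Q_0)$ and $S=(S_0+I_2Q_0)/(1+I_1Q_0)$ near $\R^2\times\Cu$. Invariance gives analyticity everywhere.
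\end{proof}

A prime on a function of $q$ denotes its gradient. Given $\kappa\in(0,1)$, set
\[
V:=|S'|^2-10S+Q,\qquad U:=14S-|S'|^2-\kappa\sin^3a.
\]
The function $Q_0$ is nonnegative and vanishes to fourth order on $\{\sin a=0,\ z=0\}$, and $S_0$ does not depend on $\theta$. Hence, for $z\in\Cu$,
\begin{equation}\label{point}
\begin{gathered}
|S'-S_0'|^2+|Q'|^2\le CQ,\qquad|z|^2\le C\big(\sqrt Q+\sin^2a\big),\\
|U|+|V|+|S'|^2\le C(\sin^2a+|z|^2),\qquad|\partial_\theta U|+|\partial_\theta V|\le C(a^4+|z|^4).
\end{gathered}
\end{equation}

\begin{dfn}[The target]
Write $b=(b_0,b_1)\in\Sp^2\subset\R\times\R^2$. For large constants $\Lambda,\Lambda'$, let $N:=\Sp^2\times\T\times\Sp^6$, with the real-analytic metric
\[
\Lambda g_{\Sp^2}+g_\T+\Big(\Lambda'+\frac{\mathcal V(b,q)}6\Big)g_{\Sp^6},\qquad\mathcal V(b,q):=V(q)+\big(6\Lambda+U(q)\big)b_0^2.
\]
\end{dfn}

\begin{rem}[Order of the constants]
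We choose $\kappa$ small, then $\Lambda\ge\kappa^{-2}$ large, and then a small threshold $\rho_0>0$. The size of $\Lambda'$ matters only in Lemma \ref{reduction}. The letters $c,C$, with or without indices, denote positive constants which are independent of $\kappa,\Lambda,\Lambda',\rho_0$. The letter $\eta$ denotes a positive quantity, changing from line to line, which for fixed $\kappa$ can be made arbitrarily small by the choice of $\Lambda$ and $\rho_0$.
\end{rem}

For invariant maps $\phi=(b,q):B_1\to\Sp^2\times\R^{d+2}$ consider
\[
\mathcal E(\phi):=\int_{B_1}\Lambda|\nabla b|^2+|\nabla q|^2+\frac{\mathcal V(b,q)}{|x|^2}.
\]
Given an invariant boundary datum in $W^{1,2}(\Sigma)$ with $z\in\Cu$, the direct method provides a minimizer of $\mathcal E$ among invariant maps. Folding $z$ into $\Cu$ by reflections does not change $\mathcal E$. We can therefore assume $z\in\Cu$, and we then call $\phi$ a \textbf{reduced minimizer}.

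\begin{lem}\label{reduction}
If $\Lambda'$ is large enough in terms of $\Lambda$, then for every reduced minimizer $\phi$ the map $u:=(\phi,x/|x|):B_1\to N$ is energy minimizing.
\end{lem}
\begin{proof}
As for the equator map \cite{JK}, the point is that $25/4>6$. Let $\omega_0=x/|x|$ and let $(\tilde\phi,\omega)$ be any competitor in $B_1$. Its $\T$-component has a $W^{1,2}$ lift with the same trace as $q$: extend its difference with $q$ by zero, and use that $W^{1,2}$ maps from a ball to a circle lift \cite{BZ}.

Put $h=\omega-\omega_0$ and $\mu=\Lambda'+\mathcal V(\tilde\phi)/6$. Let $\nabla^\circ$ be the gradient along the spheres on which $|x|$ and $w$ are constant. Since $-\Delta\omega_0=6\omega_0/|x|^2$ and $2\omega_0\cdot h=-|h|^2$,
\[
\int_{B_1}\mu\big(|\nabla\omega|^2-|\nabla\omega_0|^2\big)=\int_{B_1}\mu|\nabla h|^2-6\mu\frac{|h|^2}{|x|^2}-2\frac{h\cdot\nabla^\circ\mu}{|x|}.
\]
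We have $|\mu-\Lambda'|\le C(\Lambda)$, $|\nabla^\circ\mu|\le C(\Lambda)|\nabla^\circ\tilde\phi|$, and $\int_{B_1}|\nabla h|^2\ge\frac{25}4\int_{B_1}|h|^2/|x|^2$. So for large $\Lambda'$ the right-hand side is at least $-\int_{B_1}|\nabla^\circ\tilde\phi|^2$, where $\tilde\phi$ is measured in the metric $\Lambda g_{\Sp^2}+g_\T$. Setting $\tilde\phi_e(x,w)=\tilde\phi(|x|e,w)$, we find that the energy of the competitor is at least
\[
\Lambda'\int_{B_1}|\nabla\omega_0|^2+\fint_{\Sp^6}\mathcal E(\tilde\phi_e)\,de\ \ge\ \Lambda'\int_{B_1}|\nabla\omega_0|^2+\mathcal E(\phi).
\]
The last expression is the energy of $u$.
\end{proof}

For an invariant map $(b,q)$ on $\Sigma$ we set $\hat b:=(b_0x/|x|,b_1)\in\Sp^8$, $\beta:=|b_0|/s-1$, and
\begin{gather*}
\mm(q):=(1-s^2)\Big|\partial_sq+\frac{S'(q)}s\Big|^2+\frac{Q(q)}{s^2},\qquad\dd(q):=\mm(q)+\frac{|\partial_\psi q|^2}{1-s^2},\qquad D(q):=\int\dd(q),\\
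F(b,q):=\Lambda\int\big(|\nabla\hat b|^2-8\big)+D(q)-\kappa\int\sin^3a+\int U(q)(2\beta+\beta^2).
\end{gather*}
By \eqref{point}, if $z\in\Cu$ then replacing $S,Q$ by $S_0,Q_0$ changes $\mm(q)$ by a bounded factor. Moreover $S'$ and $\sqrt Q$ are Lipschitz, so
\begin{equation}\label{lip}
\mm(q+v)\le C\Big(\mm(q)+|\partial_sv|^2+\frac{|v|^2}{s^2}\Big),\qquad\dd(q+v)\le C\Big(\dd(q)+|\nabla v|^2+\frac{|v|^2}{s^2}\Big).
\end{equation}
Integrating by parts with \eqref{logs}, we get
\begin{equation}\label{expand}
\int\mm(q)=\int(1-s^2)|\partial_sq|^2+\frac{P(q,s)}{s^2},\qquad P:=V+s^2(U+\kappa\sin^3a).
\end{equation}

The group $O(1)\times O(2)$ acts on $\R\times\R^2$ and on $\R^7\times\R^2$. For $R$ in this group and $\vartheta\in\R$, define the cones
\[
\cc_{\vartheta,R}(X):=\Big(\frac{R(|x|,w)}{|X|},\,(\vartheta,0,0),\,\frac x{|x|}\Big).
\]
They satisfy $|\nabla\cc_{\vartheta,R}|^2=8\Lambda|X|^{-2}+6\Lambda'|x|^{-2}$. We call $\Theta_0$ their common density.

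Let $\phi$ be a reduced minimizer and let $p\in\A$ with $B_{e^{-t}}(p)\subset B_1$. The \textbf{slice} at time $t$ is $(b(t),q(t)):=\phi(p+e^{-t}\,\cdot)|_\Sigma$. A dot denotes $\partial_t$, and
\[
K:=\Lambda\|\dot b\|^2+\|\dot q\|^2,\qquad H_p(t):=\Theta(u,p,e^{-t})-\Theta_0.
\]

\begin{prop}[Monotonicity formula]\label{monprop}
We have
\begin{equation}\label{H}
H_p(t)=\int_0^\infty e^{-7\sigma}(K+F)(t+\sigma)\,d\sigma,\qquad\dot H_p=-2K.
\end{equation}
Moreover, for a.e. $t$ the following holds, with $(b,q)=(b(t),q(t))$. For every finite energy path $(q_\sigma)_{\sigma\ge0}$ of invariant maps $\Sigma\to\R^{d+2}$ with $q_0=q$,
\begin{equation}\label{gain}
K(t)\ge7\int_0^\infty e^{-7\sigma}\big(F(b,q)-F(b,q_\sigma)-\|\partial_\sigma q_\sigma\|^2\big)\,d\sigma.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{expand} and the identity $|\nabla\hat b|^2=|\nabla b|^2+6b_0^2/s^2$, the energy of $(b,q,x/|x|)$ on $\Sigma$ equals $F(b,q)+7\Theta_0$. Together with \eqref{mono} this gives \eqref{H}. Differentiating the first identity and comparing with the second, we get $K=F-7H_p$ a.e. Now bound $H_p(t)$ from above by using the competitor with slices $(b,q_\sigma)$.
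\end{proof}

\section{Trapping near the family of cones}

For $\rho\in\R$ let $a_\rho(s)$ solve $s\,\partial_sa=-\gamma\sin a\cos a$ with $a_\rho(1)=\rho$. Then $s^\gamma\le\partial_\rho a_\rho\le s^{-\gamma}$. Since $\gamma<5/2$, it follows that
\begin{equation}\label{arho}
\|a_\rho-a_{\rho'}\|_1\le C|\rho-\rho'|.
\end{equation}
For small $\rho>0$ define $\eps$ by $\eps^\gamma=\tan\rho$, so that $\eps^7=\tan^3\rho$. Then $\tan a_\rho=(\eps/s)^\gamma$, and
\[
f:=\Phi(a_\rho)=\big(1+(s/\eps)^{4\gamma}\big)^{-1/2}\qquad\text{solves}\qquad s\,\partial_sf=-2\gamma(1-f^2)f.
\]
We set
\[
M=M(\rho):=\kappa\int\sin^3a_\rho,\qquad W:=\int_0^{\sqrt\eps}\frac{f^2s^6}{1-s^2}\,ds.
\]
Direct computation gives $M=(2\pi/\gamma+o(1))\,\kappa\rho^3\log(1/\rho)$ as $\rho\to0$, so $\rho^3\le\eta M$ for $\rho\le\rho_0$. It also gives
\begin{equation}\label{ints}
\begin{gathered}
a_\rho\le C\eps^2s^{-2},\qquad\int a_\rho^4\le C\rho^3,\qquad c\rho^3\le W\le C\rho^3,\\
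\int\frac{f^2}{s^2}\le C\eps^5,\qquad\int s^2f^2\le C\eps^9,\qquad\int_{\{s>\sqrt\eps\}}\frac{f^2}{s^2}\le C\eps^{7+1/6}.
\end{gathered}
\end{equation}
Note that $\sqrt M=o(\rho)$. So, for small $\rho_0$, a change of $\rho$ by $O(\sqrt M)$ changes $\rho$ and $M$ by at most a factor $2$. We use this without further comment.

Let $\chi(s)$ be a cut-off equal to $1$ for $s\le\sqrt\eps$ and to $0$ for $s\ge2\sqrt\eps$, with $|\partial_s\chi|\le C/s$. For a $W^{1,2}$ loop $\xi(\psi)$ in $\X_\vartheta$ define the \textbf{model maps}
\begin{equation}\label{model}
q^\sharp:=(\vartheta,a_\rho,f\xi),\qquad q^*:=(\vartheta,a_\rho,\chi f\xi).
\end{equation}
By construction $\mm(q^\sharp)=0$. Hence, by \eqref{lip} and \eqref{ints},
\begin{equation}\label{Dmodel}
\int_{\{s<\sqrt\eps\}}\dd(q^*)=W\oint|\xi'|^2,\qquad\int_{\{s>\sqrt\eps\}}\dd(q^*)\le C\eps^{7+1/6}\Big(1+\oint|\xi'|^2\Big).
\end{equation}

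To an invariant map $q$ on $\Sigma$ we attach two numbers,
\[
\bar\theta:=\fint_\Sigma\theta,\qquad\rho:=\fint_{\{s>1/2\}}\alpha,
\]
where the function $\alpha$ is defined pointwise by $a=a_\alpha(s)$. Both are Lipschitz functions of $q\in L^2(\Sigma)$.

\begin{lem}\label{coerc}
If $z\in\Cu$, then $\|\theta-\bar\theta\|_1^2+\|a-a_\rho\|_1^2\le CD(q)$.
\end{lem}
\begin{proof}
We have $|\nabla\theta|^2\le C\dd(q)$, which settles the first term. Next,
\[
|(\partial_\rho a_\alpha)\nabla\alpha|^2=|\nabla a+\gamma\sin a\cos a\,\nabla\log s|^2\le C\dd(q).
\]
Put $v=a-a_\rho$. Poincar\'e's inequality for $\alpha$ on $\{s>1/10\}$ gives $\int_{\{s>1/10\}}v^2\le CD(q)$. Moreover $|\nabla v|\le\gamma|v|/s+C\sqrt{\dd(q)}$, so $|\nabla v|^2\le6v^2/s^2+C\dd(q)$. By \eqref{hardy}, $\frac14\|v/s\|^2\le CD(q)+12\|v\|^2$. The part of the last term coming from $\{s<1/10\}$ can be absorbed on the left, and the lemma follows.
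\end{proof}

Let $\phi$ be a reduced minimizer and let $\rho=\rho_p(t)$ and $\bar\theta$ be the numbers attached to its slice at time $t$. With these two numbers held fixed, define
\[
\DD_p(t):=\min_R\int_0^\infty e^{-7\sigma}\Big(K+D(q)+\|a-a_\rho\|_1^2+\|\theta-\bar\theta\|_1^2+\Lambda\|\hat b-R\|_1^2\Big)(t+\sigma)\,d\sigma,
\]
where $R\in O(1)\times O(2)$ is regarded as a map $\Sigma\to\Sigma$. Set also $Y_p(t):=\int b_1(t)\in\R^2$.

\begin{lem}\label{lower}
If $0<\rho\le\rho_0$, then
\[
H_p(t)\ge c\,\DD_p(t)-\tfrac17M(\rho)-C\rho^3-C\Lambda|Y_p(t)|^2.
\]
\end{lem}
\begin{proof}
We may assume $t=0$. Write $\langle h\rangle=\int_0^\infty e^{-7\sigma}h\,d\sigma$, and recall the one-dimensional Hardy inequality
\begin{equation}\label{time}
\tfrac{49}4\big\langle|h-h(0)|^2\big\rangle\le\big\langle|\dot h|^2\big\rangle.
\end{equation}
By Lemma \ref{coerc}, \eqref{arho} and \eqref{time},
\[
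\big\langle\|a-a_\rho\|_1^2+\|\theta-\bar\theta\|_1^2\big\rangle\le C\big\langle\|\dot q\|^2+D(q)\big\rangle.
\]

Split $\hat b=\hat b^0+\hat b^1+\hat b^2$ into spherical harmonics of degree $0$, $1$ and at least $2$. As $|\hat b|=1$,
\[
\int(|\nabla\hat b|^2-8)\ge\tfrac12\|\hat b^2\|_1^2-8\|\hat b^0\|^2.
\]
Let $A=\hat b^1(0)$. By invariance, $A$ is a linear map which acts as a scalar on $\R^7$ and preserves $\R^2$, and $\|\hat b^0(0)\|\le C|Y_p(0)|$. Since $49/4>8$, applying \eqref{time} to $\hat b^0$ and $\hat b^1$ gives
\[
\Big\langle\|\dot b\|^2+\int(|\nabla\hat b|^2-8)\Big\rangle\ge c\big\langle\|\dot b\|^2+\|\hat b-A\|_1^2\big\rangle-C|Y_p(0)|^2.
\]
On $\Sigma$ the function $|AX|^2-1$ is the quadratic form $A^TA-I$, so $|A^TA-I|\le C(1+|A|)\big\||AX|-1\big\|$. Thus the singular values of $A$ differ from $1$ by at most $C\big\||AX|-1\big\|\le C\|\hat b(\sigma)-A\|$, for every $\sigma$. So we can replace $A$ by its orthogonal part $R$ in the last display. Altogether,
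\begin{equation}\label{pos}
\Big\langle K+\Lambda\int(|\nabla\hat b|^2-8)+D(q)\Big\rangle\ge c\,\DD_p(0)-C\Lambda|Y_p(0)|^2.
\end{equation}

It remains to treat the last two terms of $F$. With $v=a-a_\rho$, we get from \eqref{point} and \eqref{ints} that
\begin{equation}\label{Ubound}
\kappa\int\sin^3a\le M+C\kappa(\rho^3+\|v\|^2),\qquad\|U(q)\|^2\le C\big(\rho^3+\|v\|^2+D(q)\big).
\end{equation}
By \eqref{hardy} we have $\|\beta\|\le C\|\hat b-R\|_1$, and therefore
\[
\Big|\int U(q)(2\beta+\beta^2)\Big|\le\kappa\|U(q)\|^2+C\kappa^{-1}\|\hat b-R\|_1^2.
\]
Since $\kappa^{-1}\le\kappa\Lambda$, these two terms contribute at least $-M/7-C\rho^3-C\kappa\DD_p(0)$ to \eqref{H}. For small $\kappa$ the lemma follows from \eqref{pos}.
\end{proof}

Now fix an integer $j\ge1$ and $\theta_0\in\R$. Let $\phi$ be a reduced minimizer with boundary datum
\begin{equation}\label{datum}
b=(s,w),\qquad q=q^*\ \text{ with }\ \vartheta=\theta_0,\quad\rho=\rho_{in},\quad\xi(\psi)=\iota(\theta_0,j\ell\psi,j\ell\psi).
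\end{equation}
Here $\rho_{in}>0$ is taken small in terms of $j$, $\theta_0$ and all the previous constants. The singular point of $\phi$ that we want to follow need not be the origin, and we locate it next.

\begin{prop}[Trapping]\label{trap}
There are $p_*\in\A\cap B_{1/10}$ and $t_*\in[3,\infty]$ with the following properties. Consider the slices $\phi(\min\{t,1\}p_*+e^{-t}\,\cdot)|_\Sigma$ and their parameters $\rho(t)$, $\bar\theta(t)$. Put $M(t)=M(\rho(t))$ and $H=H_{p_*}$. Then, for finite $t$:
\begin{enumerate}
\item $0<\rho(t)\le\rho_0$ if $0\le t\le t_*$, and $\rho(t_*)>\rho_0/2$ if $t_*<\infty$;
\item $-CM(t)\le H(t)<0$ and $\DD_{p_*}(t)\le CM(t)$ if $1\le t\le t_*$;
\item $\int_t^{t+2}(\|\dot q\|^2+D(q))\le CM(t)$ if $0\le t\le t_*$. In particular $\rho$ and $\bar\theta$ vary by at most $C\sqrt{M(t)}$ on $[t,t+2]$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: nearby centres.} Let $M_0=M(\rho_{in})$; in this step $o(\cdot)$ refers to $\rho_{in}\to0$. We claim that $H_p(1)<0$ for all $p\in\A$ with $|p|\le C\sqrt{M_0}$, where $C$ is any fixed constant.

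Comparison with the homogeneous extension of \eqref{datum}, together with \eqref{Dmodel}, gives $H_0(0)\le-M_0/7+o(M_0)$. Since $Y_0(0)=0$, Lemma \ref{lower} yields $\DD_0(0)=o(M_0)$. By \eqref{point} and \eqref{hardy}, the function $h=|\nabla u|^2-|\nabla\cc_{\theta_0,R}|^2$ satisfies
\[
\|h\|_{L^1(B_1)}\le C(\Lambda)\big(\DD_0(0)^{1/2}+\rho_{in}^2\big)=o\big(\sqrt{M_0}\big).
\]
The formula for $|\nabla\cc_{\theta_0,R}|^2$ shows that $\Theta(\cc_{\theta_0,R},p,r)\le\Theta_0$ for $p\in\A$. The function $\varphi=\int_{1/2}^{3/4}\mathbf 1_{B_r}\,dr$ is $1$-Lipschitz, so
\[
\int_{1/2}^{3/4}r^7H_p(-\log r)\,dr\le\int_{B_1}\varphi(\cdot-p)\,h\le\int_{B_1}\varphi h+o(M_0)\le H_0(0)\int_{1/2}^{3/4}r^7dr+o(M_0)<0.
\]
The claim follows by monotonicity.

\textbf{Step 2: one scale.} Suppose that $H_p(t)\le0$, $Y_p(t)=0$ and $0<\rho:=\rho_p(t)\le\rho_0$. Rescale so that $p=0$ and $t=0$. By Lemma \ref{lower}, $\DD_0(0)\le CM$. Thus, in $W^{1,2}(B_1)$, the map $\hat b$ is within $C\sqrt{M/\Lambda}$ of $RX/|X|$, and $a$ is within $C\sqrt M$ of $a_\rho(|x|/|X|)$. By the trace theorem, for small $p'\in\A$ and $t'\in[1,2]$,
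\begin{equation}\label{shift}
\begin{aligned}
Y_{p'}(t')&=\tfrac89|\Sigma|\,e^{t'}Rp'+O\big(|p'|^2+\sqrt{M/\Lambda}\big),\\
\rho_{p'}(t')&=\rho+O\big(|p'|+\sqrt M\big).
\end{aligned}
\end{equation}
The map $p'\mapsto Y_{p'}(1)$ is continuous. By Brouwer's theorem it has a zero with $|p'|\le C_*\sqrt{M/\Lambda}$.

\textbf{Step 3: iteration.} Start from $p_0=0$. As long as $\rho_k:=\rho_{p_k}(k)$ is at most $\rho_0/2$, Step 2 gives $p_{k+1}$ such that, with $M_k=M(\rho_k)$,
\[
Y_{p_{k+1}}(k+1)=0,\qquad|p_{k+1}-p_k|\le C_*e^{-k}\sqrt{M_k/\Lambda},\qquad\rho_{k+1}>0,\qquad M_{k+1}\le2M_k.
\]
(For $k=0$ the parameter is $\rho_{in}$.) Since $\sqrt2<e$, summation gives $|p_l-p_k|\le3C_*e^{-k}\sqrt{M_k/\Lambda}$ for $l>k$. In particular Step 1 applies to every $p_l$, so that $H_{p_l}(l)<0$ and the iteration can continue.

Let $t_*$ be the first index at which the parameter exceeds $\rho_0/2$, and let $p_*=p_{t_*}$. If there is no such index, let $t_*=\infty$ and $p_*=\lim p_k$. For $k<t_*$ and $t\in[k+1,k+2]$, formula \eqref{shift} gives $\Lambda|Y_{p_*}(t)|^2\le CM_k$ and $|\rho(t)-\rho_{p_k}(k)|\le C\sqrt{M_k}$. Step 1 and Lemma \ref{lower} now imply all the assertions for $t\ge1$.

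\textbf{Step 4: the interval $[0,1]$.} These slices are the centred slices of $\phi\circ\Psi$, where $\Psi(X)=X-p_*\log|X|$ on $\{e^{-1}\le|X|\le1\}$. The quantity $\int_0^1(\|\dot q\|^2+D(q))$ is comparable with the integral over this annulus of
\[
\Big|\nabla q+\nabla\log\frac{|x|}{|X|}\otimes S'(q)\Big|^2+\frac{Q(q)}{|x|^2}.
\]
The map $\Psi$ preserves $x$ and is $C|p_*|$-close to the identity in $C^1$. So for $\phi\circ\Psi$ this integral is at most $C(\DD_0(0)+|p_*|^2)\le CM_0$. This proves (1) and (3) for $t\le1$.
\end{proof}

\begin{dfn}[Good times]
A time $t\in[1,t_*]$ is \textbf{good} if \eqref{gain} holds at $t$ and
\[
D(q(t))+\Lambda\|\beta(t)\|^2\le C_1M(t).
\]
By Proposition \ref{trap} we can fix $C_1$ so that good times fill at least half of each unit interval in $[1,t_*]$. The displayed inequality also holds at $t=0$, and we call $0$ a good time as well.
\end{dfn}

\section{Persistence of the winding class}

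Given $\rho\in(0,\rho_0]$ and an invariant map $q$ with $z\in\Cu$, define the loop
\[
\zeta(\psi):=\frac1W\int_0^{\sqrt\eps}\frac{z(s,\psi)}{f(s)}\,\frac{f^2s^6}{1-s^2}\,ds.
\]
By Jensen's inequality,
\begin{equation}\label{jensen}
W\oint|\zeta'|^2\le\int_{\{s<\sqrt\eps\}}\frac{|\partial_\psi z|^2}{1-s^2}.
\end{equation}

\begin{lem}\label{loop}
For every $\vartheta\in\R$ and $s_1\in[\sqrt\eps,1]$,
\[
\int_{\{s<s_1\}}\frac{|z-f\zeta|^2}{s^2}+\eps^5\oint\dist\big((\vartheta,\zeta),\Y\big)^2\le C\int_{\{s<s_1\}}\mm(q)+\frac{|a-a_\rho|^2+|\theta-\vartheta|^2}{s^2}.
\]
\end{lem}
\begin{proof}
Fix $\psi$ and let $h=z/f$. Then $f\partial_sh=\partial_sz+2\gamma(1-f^2)z/s$. Since $\big||z|^2-f^2\big|\le C(\sqrt Q+|a-a_\rho|)$, we get
\[
(1-s^2)f^2|\partial_sh|^2\le C\big(\mm(q)+|a-a_\rho|^2/s^2\big).
\]
In the variable $\sigma=\log(s/\eps)$, the weight $f^2s^5$ is comparable with $\eps^5\min\{e^{5\sigma},e^{-13\sigma/3}\}$. Applying the analogue of \eqref{time} on both sides of $\sigma=0$, we obtain
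\[
\int_0^{s_1}|h-h(\eps)|^2f^2s^4\,ds\le C\int_0^{s_1}(1-s^2)|\partial_sh|^2f^2s^6\,ds.
\]
The factor $1-s^2$ is harmless, because for $s>1/2$ we have $|h(s)-h(\frac12)|^2\le|\log(1-s)|\int_{1/2}^s(1-s')|\partial_sh|^2ds'$. By Cauchy--Schwarz and \eqref{ints}, $\eps^5|\zeta-h(\eps)|^2$ is bounded by a multiple of the left-hand side. So we may replace $h(\eps)$ by $\zeta$, and this estimates the first term.

For $s\in[\eps,2\eps]$ we have $f\ge c$. By Lemma \ref{bundle}(1),
\[
\dist\big((\vartheta,h),\Y\big)^2\le CQ_0(\vartheta,a_\rho,z)\le C\big(Q(q)+|a-a_\rho|^2+|\theta-\vartheta|^2\big).
\]
Integrate this against $s^4ds$ over $[\eps,2\eps]$ and use the estimate of the first term.
\end{proof}

For a map $h$ into $\R^{d+1}$ write $e_\eps(h)=|\nabla h|^2+\eps^{-2}\dist(h,\Y)^2$. A loop with $\oint e_\eps(h)\le\log(1/\eps)$ satisfies $\sup\dist(h,\Y)^2\le C\eps\log(1/\eps)$. For small $\eps$ it therefore defines a free homotopy class in $\Y$. The next lemma is a rough form of the vortex lower bounds of \cite{Je,Sa}. Its proof uses an integration over scales, as in \cite{BBN}.

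\begin{lem}\label{vortex}
There is $c_0\in(0,1)$ such that the following holds for small $\eps$. Let $h\in W^{1,2}([t_1,t_2]\times\Sp^1,\R^{d+1})$. Suppose that the integral of $e_\eps(h)$ is at most $c_0\log(1/\eps)$, and that so is $\oint e_\eps$ for both boundary loops. Then the two loops define the same class in $\Y$.
\end{lem}
\begin{proof}
Extend $h$, constantly in $t$, by a length $2\eps^{1/4}$ at both ends. Call $\Omega$ the longer cylinder; the energy increases by at most $1$. For $r\in[\eps^{1/2},\eps^{1/4}]$ let $h_r$ be the average of $h$ over discs of radius $r$. It is continuous on $[t_1-\eps^{1/4},t_2+\eps^{1/4}]\times\Sp^1$, and on the boundary of this set it is uniformly close to the given loops.

Suppose that the classes differ. Then $h_r$ leaves a fixed tubular neighbourhood of $\Y$ at the centre of some disc $\mathbb D_r$. Since $\fint_{\mathbb D_r}\dist(h,\Y)^2\le C\eps\log(1/\eps)$, Poincar\'e's inequality gives $\fint_{\mathbb D_r}r|\nabla h|\ge2c_1$. Hence
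\[
r^{-2}\int_\Omega(r|\nabla h|-c_1)_+\ge\pi c_1\qquad\text{for all }r\in[\eps^{1/2},\eps^{1/4}].
\]
We integrate against $dr/r$ and use $\int_0^\infty r^{-3}(r\lambda-c_1)_+\,dr=\lambda^2/(2c_1)$. The result is $\int_\Omega|\nabla h|^2\ge\frac\pi2c_1^2\log(1/\eps)$, a contradiction if $c_0<c_1^2$.
\end{proof}

We return to the minimizer of Proposition \ref{trap}. The affine loop $\psi\mapsto j\ell(\psi,\psi)$ has $\bar g_\theta$-energy
\[
L(\theta):=4\pi j^2\ell^2\cosh2\theta.
\]

\begin{prop}\label{class}
Let $t$ be a good time and let $\zeta$ be the loop defined by $q(t)$ and $\rho(t)$. Then $\zeta$ is within $\eps^{1/4}$ of $\X_{\bar\theta(t)}$, and its nearest point projection has the form $\xi=\iota(\bar\theta(t),y)$, where $y:\R\to\R^2$ and $y(\psi)-j\ell(\psi,\psi)$ is $2\pi$-periodic. Moreover,
\begin{equation}\label{star}
L(\bar\theta(t))\le C\log\frac1{\rho(t)}\qquad\text{for all finite }t\in[0,t_*].
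\end{equation}
\end{prop}
\begin{proof}
Let $t_1<t_2\le t_1+2$ be good times. Define $\zeta(t,\cdot)$ on $[t_1,t_2]$ using the fixed value $\rho=\rho(t_1)$, and let $h=(\bar\theta(t_1),\zeta)$. We combine \eqref{jensen}, its analogue for $\partial_t\zeta$, Lemmas \ref{coerc} and \ref{loop}, \eqref{arho} and Proposition \ref{trap}(3). They show that the three energies in Lemma \ref{vortex} are at most
\[
CM/\rho^3\le C\kappa\log(1/\eps).
\]
We now fix $\kappa$ so small that $C\kappa\le c_0$. Then $h(t_1,\cdot)$ and $h(t_2,\cdot)$ define the same class. At time $t_2$, move the reference values linearly from $(\rho(t_1),\bar\theta(t_1))$ to $(\rho(t_2),\bar\theta(t_2))$. The loop moves continuously and its energy bound persists, so its class does not change.

Therefore, at every good time, the class of $(\bar\theta,\zeta)$ is the class of the loop in \eqref{datum}. Since $\X$ is diffeomorphic to $\R\times\R^2/\Gamma$, the first assertion follows. At a good time we then have
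\[
L(\bar\theta)\le\oint\bar g_{\bar\theta}(y',y')\le C\oint|\zeta'|^2\le CM/W.
\]
This gives \eqref{star} at good times, and Proposition \ref{trap}(3) extends it to all times.
\end{proof}

\section{The fundamental \L{}ojasiewicz type estimate}

\begin{prop}\label{loj}
There is $c_2>0$ such that, if $\Lambda$ is large and $\rho_0$ is small, the following holds at every good time $t\ge1$.
\begin{enumerate}
\item If $WL(\bar\theta)\le c_2M$, then $K\ge cM^2/\rho^2$.
\item If $\bar\theta\ge1$, then $K\ge cM^2$.
\end{enumerate}
\end{prop}

Since $M^2/\rho^2\le\rho^3$, there is nothing to prove when $K>\rho^3$. Throughout this section we fix a good time with
\[
K\le\rho^3\le\eta M.
\]
We write $F(\cdot)=F(b,\cdot)$ and $L=L(\bar\theta)$.

\subsection{Some technical lemmata}
Let $\zeta,\xi,y$ be as in Proposition \ref{class}. Let $y^\circ$ be the affine map with slope $j\ell(1,1)$ such that $y-y^\circ$ has mean zero. Put $E:=\oint\bar g_{\bar\theta}\big((y-y^\circ)',(y-y^\circ)'\big)$, so that $\oint\bar g_{\bar\theta}(y',y')=L+E$. Let $q^\sharp,q^*$ be the models \eqref{model} given by $\bar\theta,\rho,\xi$, and let $v:=q-q^*$. We claim that
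\begin{equation}\label{v}
W\oint|\xi'|^2+D(q^*)+\int|\nabla v|^2+\frac{|v|^2}{s^2}\le CM.
\end{equation}
The first two terms are bounded by \eqref{jensen} and \eqref{Dmodel}. Since $|\zeta-\xi|\le C\dist((\bar\theta,\zeta),\Y)$ and
\begin{equation}\label{split}
z-\chi f\xi=(z-f\zeta)+f(\zeta-\xi)+(1-\chi)f\xi,
\end{equation}
the last term is bounded by Lemmas \ref{coerc} and \ref{loop} and by \eqref{ints}. Finally, $|\nabla v|\le\sqrt{\dd(q)}+\sqrt{\dd(q^*)}+C|v|/s$.

\begin{lem}\label{FD}
If $\|h\|_1^2\le CM$, then
\begin{equation}\label{small}
\int a_\rho^2|h|+a_\rho|h|^2+\eps^{-1}|h|^{8/3}\le\eta M.
\end{equation}
If $\tilde q=(\tilde\theta,\tilde a,\tilde z)$ satisfies $\tilde z\in\Cu$ and $D(\tilde q)+\|\tilde a-a_\rho\|_1^2\le CM$, then
\[
F(q)-F(\tilde q)=D(q)-D(\tilde q)+O(\eta M).
\]
\end{lem}
\begin{proof}
By \eqref{ints}, \eqref{hardy} and the embedding $W^{1,2}(\Sp^8)\subset L^{8/3}$, the three terms in \eqref{small} are at most $C\rho^{3/2}\sqrt M$, $C\eps^2M$ and $C\eps^{-1}M^{4/3}$. Each is at most $\eta M$. Taking $h=\tilde a-a_\rho$ gives $\kappa\int\sin^3\tilde a=M+O(\eta M)$. By \eqref{Ubound} and $\Lambda\|\beta\|^2\le C_1M$, the last term of $F(\tilde q)$ is $O(M/\sqrt\Lambda)$. The same estimates apply to $q$.
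\end{proof}

The next lemma says that, near the singular circle, the slice is close to a model built on an almost geodesic loop.

\begin{lem}\label{close}
There is $s_0\in[2\sqrt\eps,\eps^{1/4}]$ such that
\[
\int_{\{s<s_0\}}\frac{|v|^2}{s^2}+W\oint|\zeta'-\xi'|^2\le\eta M,\qquad WE\le10^{-3}WL+\eta M.
\]
\end{lem}
\begin{proof}
The range of $s_0$ contains at least $c\log(1/\eps)$ disjoint dyadic intervals. By \eqref{v} we can choose $s_0$ with
\begin{equation}\label{pigeon}
\int_{\{s_0<s<2s_0\}}\dd(q)+|\nabla v|^2+\frac{|v|^2}{s^2}\le\eta M.
\end{equation}
Let $\chi_0$ be a cut-off equal to $1$ for $s\le s_0$ and to $0$ for $s\ge2s_0$, and let $\tilde q=q-\chi_0v$. By \eqref{lip}, \eqref{Dmodel} and \eqref{pigeon},
\[
D(q)-D(\tilde q)=I+O(\eta M),\qquad I:=\int_{\{s<s_0\}}\dd(q)-W\oint|\xi'|^2.
\]
As $\zeta-\xi$ is normal to $\X_{\bar\theta}$, we have $|(\zeta-\xi)'\cdot\xi'|\le C|\zeta-\xi||\xi'|^2$. So \eqref{jensen} gives
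\begin{equation}\label{Ilow}
I\ge\int_{\{s<s_0\}}\mm(q)+W\oint|\zeta'-\xi'|^2-\eta M.
\end{equation}

\textbf{First competitor.} Take $q_\sigma=q-\min\{\sigma/s_0,1\}\chi_0v$. By \eqref{lip} and \eqref{v}, Lemma \ref{FD} applies to each $q_\sigma$. For $\sigma<s_0$ we have $\|\partial_\sigma q_\sigma\|^2\le4\|v/s\|^2\le CM$. So this range contributes $O(s_0M)$ to \eqref{gain}, and we obtain $I\le K+\eta M\le\eta M$. Hence both integrals in \eqref{Ilow} are at most $\eta M$.

Let $h$ be $a-a_\rho$ or $\theta-\bar\theta$. Then $|\partial_sh|\le\gamma|h|/s+C\sqrt{\mm(q)}$ for $s<2s_0$. Hardy's inequality for the measure $s^6ds$ and \eqref{pigeon} give
\[
\tfrac52\|\chi_0h/s\|\le\|\partial_s(\chi_0h)\|\le\gamma\|\chi_0h/s\|+\sqrt{\eta M}.
\]
Since $\gamma<5/2$, we get $\|\chi_0h/s\|^2\le\eta M$. The first assertion now follows from \eqref{split} and Lemma \ref{loop} with $s_1=s_0$.

\textbf{Second competitor.} Follow the same path up to $\sigma=s_0$, and continue with
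\[
q_{s_0+\sigma}=\tilde q+\big(0,0,\chi f(\xi_\sigma-\xi)\big),\qquad\xi_\sigma=\iota\big(\bar\theta,\,y^\circ+e^{-\sigma/20}(y-y^\circ)\big).
\]
On the support of $\chi$ this map is the model built on $\xi_\sigma$. By Lemma \ref{FD}, \eqref{Dmodel}, Lemma \ref{bundle}(4) and the bound $I\ge-\eta M$,
\[
F(q)-F(q_{s_0+\sigma})\ge(1-e^{-\sigma/10})WE-2\eta_0W(L+E)-\eta M.
\]
Wirtinger's inequality for $y-y^\circ$ gives $\|\partial_\sigma q_{s_0+\sigma}\|^2\le WE/200$. Inserting both bounds in \eqref{gain}, we find
\[
\Big(\frac1{71}-\frac1{200}-2\eta_0\Big)WE\le2\eta_0WL+\eta M,
\]
which implies the second assertion.
\end{proof}

\subsection{Proof of the fundamental estimate}
The Hessian of $\mathcal V$ in $q$ is bounded by $C$. By \eqref{hardy}, for invariant $\delta\in W^{1,2}(\Sigma,\R^{d+2})$ and $\lambda\in\R$,
\[
F(q+\lambda\delta)\le F(q)+\lambda\,dF(q)[\delta]+C\lambda^2\|\delta\|_1^2.
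\]
We use the path $q+\lambda(1-e^{-\sigma})\delta$ in \eqref{gain} and optimize in $\lambda$. This yields
\begin{equation}\label{slope}
K\ge c\,\big|dF(q)[\delta]\big|^2/\|\delta\|_1^2.
\end{equation}
Differentiating $q^\sharp$ with respect to $\log\tan\rho$ and to $\bar\theta$, with $y$ fixed, produces the fields
\[
\delta_1^\sharp=\big(0,\ \sin a_\rho\cos a_\rho,\ 2(1-f^2)f\xi\big),\qquad\delta_2^\sharp=(1,0,fZ),\qquad Z:=\partial_\theta\iota(\bar\theta,y).
\]
Here $|Z|\le C$ and $|Z'|\le C|\xi'|$. Let $\delta_i$ be obtained from $\delta_i^\sharp$ by multiplying its last component by $\chi$. By \eqref{ints} and \eqref{v},
\begin{equation}\label{deltas}
\|\delta_1\|_1^2\le C(\rho^2+\eps^5+M)\le C\rho^2,\qquad\|\delta_2\|_1^2\le C.
\end{equation}
We now compute $dF(q)[\delta]$ term by term, for $\delta=\delta_1,\delta_2$.

\textbf{The term $\mathcal F(q):=\int\mm(q)$.} Since $\mm$ is the sum of a square and of $Q/s^2$, \eqref{point} and \eqref{ints} give
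\[
\big|d\mathcal F(q)[\delta-\delta^\sharp]\big|\le C\sqrt M\Big(\int_{\{s>\sqrt\eps\}}\frac{f^2}{s^2}\Big)^{1/2}\le\eta M.
\]
The maps $q^\sharp$ are zeros of $\mathcal F\ge0$, for all values of $\rho$ and $\bar\theta$. So $q^\sharp$ solves the Euler--Lagrange equation of \eqref{expand}, and $\delta^\sharp$ solves the linearized equation. Test the first with $\delta^\sharp$ and the second with $v^\sharp:=q-q^\sharp$. This gives
\[
d\mathcal F(q)[\delta^\sharp]=\int\big(P'(q)-P'(q^\sharp)-P''(q^\sharp)v^\sharp\big)\cdot\frac{\delta^\sharp}{s^2}.
\]
Note that $|v^\sharp-v|\le(1-\chi)f$. The integrand is at most $C|v^\sharp|^2/s^2$, so by Lemma \ref{close} the region $\{s<s_0\}$ contributes $O(\eta M)$.

On $\{s>s_0\}$ the $a$- and $z$-components of $q^\sharp$ and $\delta^\sharp$ are $O(\eps)$. By \eqref{point}, the Hessian of $\partial_\theta P$ is $O(\min\{|a|+|z|,1\})$. Hence the integrand there is at most
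\[
C\big(\eps+\min\{|v^\sharp|,1\}\big)\frac{|v^\sharp|^2}{s^2}\le C\Big(\eps\frac{|v|^2}{s^2}+\frac{|v|^{8/3}}\eps+\frac{f^2}{s^2}\Big).
\]
By \eqref{v}, \eqref{small} and \eqref{ints}, we conclude that $d\mathcal F(q)[\delta]=O(\eta M)$.

\textbf{The term containing $U$.} By \eqref{point}, $|U'(q)\cdot\delta|\le|U'(q^*)\cdot\delta|+C|v|\le C(a_\rho^2+|v|)$. The function $U'(q)\cdot\delta$ is also bounded. So this term contributes at most $C\sqrt M\|\beta\|+C\|\beta\|^2\le\eta M$ in absolute value.

\textbf{The term $-\kappa\int\sin^3a$.} It contributes $0$ for $\delta_2$. For $\delta_1$, by \eqref{small} and \eqref{ints}, it contributes
\[
-3\kappa\int\sin^3a_\rho\cos^2a_\rho+O(\eta M)=-3M+O(\eta M).
\]

\textbf{The angular term.} Its contribution is $2\int\partial_\psi q\cdot\partial_\psi\delta/(1-s^2)$. For $\delta_1$, by Cauchy--Schwarz and Lemma \ref{close}, this is at most
\[
C\sqrt M\Big(W\oint|\xi'|^2\Big)^{1/2}\le C\sqrt{MWL}+\eta M.
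\]
For $\delta_2$, by the definition of $\zeta$ and Lemma \ref{close}, it equals
\[
2W\oint\zeta'\cdot Z'+O(\eta M)=2W\oint\xi'\cdot Z'+O(\eta M)=W\oint\partial_\theta g_{\bar\theta}(y',y')+O(\eta M).
\]
The form $\partial_\theta\bar g_\theta$ has constant coefficients and $|\partial_\theta\bar g_\theta|\le2\bar g_\theta$. By Lemma \ref{bundle}(4),
\[
\oint\partial_\theta g_{\bar\theta}(y',y')\ge2L\tanh2\bar\theta-2E-\eta_0(L+E).
\]

\textbf{Conclusion.} Using Lemma \ref{close} once more, together with $\tanh2>0.9$, we obtain
\[
dF(q)[\delta_1]\le-3M+C\sqrt{MWL}+\eta M,\qquad dF(q)[\delta_2]\ge WL-\eta M\quad\text{if }\bar\theta\ge1.
\]
Fix $c_2\le1$ with $C\sqrt{c_2}\le1$. Then fix $\Lambda$ and $\rho_0$ so that $\eta\le c_2/2$. If $WL\le c_2M$, then $dF(q)[\delta_1]\le-M$, and \eqref{slope} and \eqref{deltas} give $K\ge cM^2/\rho^2\ge cM^2$. If $WL>c_2M$ and $\bar\theta\ge1$, then $dF(q)[\delta_2]\ge c_2M/2$, and they give $K\ge cM^2$. This proves Proposition \ref{loj}.\qed

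\section{Proof of the main theorems}

All the constants are now fixed, and so is the manifold $N$. It does not depend on $j$ or $\theta_0$.

\subsection{A model problem: accumulation of densities}
The proof of Theorem \ref{dens} needs only the persistence of the winding class. Take $\theta_0=0$ and $j$ large in \eqref{datum}. By \eqref{star}, $\rho(t)\le e^{-cj^2}<\rho_0/2$ on $[0,t_*]$. Hence $t_*=\infty$. By monotonicity and Proposition \ref{trap}(2),
\[
-CM\big(e^{-cj^2}\big)\le\lim_{t\to\infty}H(t)\le H(1)<0.
\]
Let $\cc_j$ be any tangent map of $u$ at $p_*$. It is a minimizing cone with $\Theta(\cc_j)<\Theta_0$, and $\Theta(\cc_j)\to\Theta_0$ as $j\to\infty$. Along a subsequence the densities increase strictly and the cones converge strongly to a minimizing cone of density $\Theta_0$. By homogeneity they also converge in $W^{1,2}(\Sigma)$. This proves Theorem \ref{dens}.\qed

\subsection{Tangent maps at infinity}
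From now on $j=1$. The next lemma guarantees that the motion of $\bar\theta$ is not lost when we pass to the limit.

\begin{lem}\label{speed}
For every $J\ge1$ there is $T_J<\infty$, independent of $\theta_0$ and $\rho_{in}$, with the following property. Suppose that $1\le\bar\theta\le J$ on $[t_1,t_2]\subset[1,t_*]$ and that $\bar\theta(t_1)=J$. Then $\bar\theta(t')\ge J-1$ for some $t'\in[t_1,t_2]$ with $t_2-t'\le T_J$.
\end{lem}
\begin{proof}
Since $M/W\to\infty$ as $\rho\to0$, we can choose $r_J>0$ such that $WL(J)\le c_2M$ whenever $\rho\le2r_J$. Let $l\ge0$ be the first integer with $\rho(t_1+l)>r_J$ or $t_1+l+1>t_2$. Put $t'=t_1+l$ and $h_k=-H(t_1+k)>0$.

Let $k<l$. At good times in $[t_1+k,t_1+k+1]$, Propositions \ref{loj}(1) and \ref{trap}(2) give
\[
K\ge cM^2/\rho^2\ge cM^{4/3}\ge ch_{k+1}^{4/3}.
\]
Since $\dot H=-2K$, it follows that $h_{k+1}-h_k\ge ch_{k+1}^{4/3}$. As in the classical argument of \L{}ojasiewicz,
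\[
|\bar\theta(t_1+k+1)-\bar\theta(t_1+k)|\le C(h_{k+1}-h_k)^{1/2}\le C\,\frac{h_{k+1}-h_k}{h_{k+1}^{2/3}}\le C\big(h_{k+1}^{1/3}-h_k^{1/3}\big).
\]
Summing, we get $|\bar\theta(t')-J|\le CM(2r_J)^{1/3}$. This is at most $1$ if $r_J$ was chosen small enough.

If $t'+1>t_2$ we are done. Otherwise $\rho(t')>r_J$, and Proposition \ref{loj}(2) on $[t',t'+1]$ gives $-H(t'+1)\ge\mu_J:=cM(r_J)^2$. By monotonicity and Proposition \ref{trap}(2), $M\ge c\mu_J$ on $[t'+1,t_2]$. By Proposition \ref{loj}(2) again, $H$ drops by at least $c\mu_J^2$ on each unit interval there. As $H\ge-C$, we obtain $t_2-t'\le2+C\mu_J^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{star} we can fix $J_0\ge1$ such that $\bar\theta(t)\ge J_0$ implies $\rho(t)\le\rho_0/2$. For each large integer $i$ consider the minimizer with $\theta_0=i$.

We claim that $\bar\theta$ takes the value $J_0$ at some first time $t_i\le t_*$. If not, then $t_*=\infty$ by Proposition \ref{trap}(1). Proposition \ref{loj}(2) would give $K\ge cM^2\ge cH(1)^2>0$ at all good times $t\ge1$, which contradicts $H\ge-C$. By Proposition \ref{trap}(3), $\bar\theta$ moves by at most $1$ in unit time, so $t_i\to\infty$.

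Let $u_i(X):=u(p_*+e^{-t_i}X)$, and translate time so that $t_i$ becomes $0$. The map $u_i$ is energy minimizing on the ball of radius $e^{t_i-1}$, where its energy ratios at the origin are below $\Theta_0$. A subsequence converges strongly in $W^{1,2}_{loc}$ to an energy minimizing map $u_\infty:\R^9\to N$ with $\sup_r\Theta(u_\infty,0,r)\le\Theta_0$.

The functions $\bar\theta_i$ satisfy $\bar\theta_i(0)=J_0$, and their derivatives are bounded in $L^2(1-t_i,0)$ by \eqref{H}. We may assume that they converge locally uniformly to a continuous function $\bar\theta_\infty$ on $(-\infty,0]$. For $J>J_0$, apply Lemma \ref{speed} between the last negative time at which $\bar\theta_i=J$ and the time $0$. In the limit we get
\[
\max_{[-T_J,0]}\bar\theta_\infty\ge J-1.
\]
Thus $\bar\theta_\infty$ is unbounded from above.

By Proposition \ref{trap}(2), \eqref{point} and \eqref{star}, for $1-t_i\le t\le0$,
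\[
\min_R\int_{B_1}\dist_N\big(u_i(e^{-t}\,\cdot),\cc_{\bar\theta_i(t),R}\big)^2\le C\rho_i(t)\le C\exp\big(-c\cosh2\bar\theta_i(t)\big).
\]
The inequality between the outer terms passes to the limit, so it holds for $u_\infty$ and $\bar\theta_\infty$ at all $t\le0$.

Now let $\vartheta\in[0,\tau)$ be arbitrary. For every large integer $k$ there is $\sigma_k\le0$ with $\bar\theta_\infty(\sigma_k)=\vartheta+k\tau$, and necessarily $\sigma_k\to-\infty$. As maps into $N$, we have $\cc_{\vartheta+k\tau,R}=\cc_{\vartheta,R}$. So a subsequence of $u_\infty(e^{-\sigma_k}\,\cdot)$ converges to a tangent map at infinity which agrees with some $\cc_{\vartheta,R}$ on $B_1$, and hence everywhere. Its image lies in $\Sp^2\times\{(\vartheta,0,0)\}\times\Sp^6$. These sets are pairwise disjoint for $\vartheta\in[0,\tau)$, and the theorem is proved.
\end{proof}

\appendix
\section{An algebraic torus bundle with hyperbolic monodromy}

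\begin{proof}[Proof of Lemma \ref{bundle}]
The lattice $\Gamma_0=\{(k+l\sqrt2,\,k-l\sqrt2):k,l\in\Z\}$ contains $(1,1)$. It is preserved by $\mathrm{diag}(e^{-\tau},e^\tau)$, which represents multiplication by the unit $3-2\sqrt2$ of $\Z[\sqrt2]$. Let $\mathcal S$ be the quotient of $\R\times\R^2/\Gamma_0$ by
\[
(\theta,y_1,y_2)\mapsto(\theta+\tau,e^{-\tau}y_1,e^\tau y_2).
\]
It is a closed orientable $3$-manifold, and the metric $d\theta^2+\bar g_\theta$ descends to it. By Nash's theorem \cite{Na}, $\mathcal S$ has a smooth isometric embedding into some $\R^m$ with $m\ge4$. Compose it with $v\mapsto m^{-1/2}(e^{i\lambda v_1},\dots,e^{i\lambda v_m})$, for a small $\lambda>0$. We obtain a homothetic embedding $\iota_0$ of $\mathcal S$ into $\Sp^{d-1}$, where $d=2m$. Rescale $y$ and $\Gamma_0$ by the factor of the homothety. This defines $\Gamma$ and $\ell$, and the metric induced by $\iota_0$ on the fibres becomes exactly $\bar g_\theta$.

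Consider the embedding $(\theta,\iota_0)$ of $\mathcal S$ into $\R/\tau\Z\times\Sp^{d-1}$. Closed orientable $3$-manifolds are parallelizable, so its normal bundle is stably trivial. The rank is $d-3>3$, so the bundle is trivial. Hence the image is the regular zero set of a smooth $\R^{d-3}$-valued map on a tubular neighbourhood. Extend this map and perturb it away from the image, so that $0$ becomes a regular value of a globally defined map $G_0$.

Following Seifert \cite{Se}, approximate $G_0$ in $C^3$ by a polynomial $G$ in $\cos(2\pi\theta/\tau)$, $\sin(2\pi\theta/\tau)$ and $z$. Then $0$ is a regular value of $G$. By the implicit function theorem, one component of its zero set is the image of an embedding $(\theta_1,\iota_1)$ of $\mathcal S$ which is as close as we wish to $(\theta,\iota_0)$ in $C^2$. The map $(\theta,y)\mapsto(\theta_1(\theta,y),y)$ defines a diffeomorphism of $\mathcal S$ which is $C^2$-close to the identity. Let $\iota$ be the composition of $\iota_1$ with its inverse. Lifting $\theta$ to $\R$ gives (1), (2) and (3). Property (4) follows from the $C^2$-closeness of $\iota$ to $\iota_0$ on the compact manifold $\mathcal S$.
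\end{proof}

\begin{thebibliography}{99}
\bibitem{BZ} F. Bethuel and X. Zheng, \emph{Density of smooth functions between two manifolds in Sobolev spaces}, J. Funct. Anal. 80 (1988).
\bibitem{BC} P. Bizo\'n and T. Chmaj, \emph{Harmonic maps between spheres}, Proc. Roy. Soc. London Ser. A 453 (1997).
\bibitem{Bo} E. B. Bogomolny, \emph{The stability of classical solutions}, Soviet J. Nuclear Phys. 24 (1976).
\bibitem{BBN} J. Bourgain, H. Brezis and H.-M. Nguyen, \emph{A new estimate for the topological degree}, C. R. Math. Acad. Sci. Paris 340 (2005).
\bibitem{Ca} R. Caniato, \emph{Sharp partial regularity of weakly pseudoholomorphic maps into projective algebraic varieties}, arXiv:2611.24815.
\bibitem{CP} R. Caniato and D. Parise, \emph{Symmetric log-epiperimetric inequality for harmonic maps with analytic target and applications}, arXiv:2505.08152.
\bibitem{CR} R. Caniato and T. Rivi\`ere, \emph{The unique tangent cone property for weakly holomorphic maps into projective algebraic varieties}, Duke Math. J. 172 (2023).
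\bibitem{Hi} J. Hirsch, \emph{Nonunique tangent maps at isolated singularities of minimizing $p$-harmonic maps}, arXiv:2509.02740.
\bibitem{HZ} Y. Huang and X. Zhao, \emph{Cylindrical Simons cones at singular points and at infinity}, arXiv:2612.29313.
\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. 343 (1983).
\bibitem{Je} R. L. Jerrard, \emph{Lower bounds for generalized Ginzburg--Landau functionals}, SIAM J. Math. Anal. 30 (1999).
\bibitem{Lu} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988).
\bibitem{Na} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956).
\bibitem{Ru} M. Rupflin, \emph{Low energy levels of harmonic maps into analytic manifolds}, arXiv:2303.00389.
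\bibitem{Sa} E. Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998).
\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982).
\bibitem{Se} H. Seifert, \emph{Algebraische Approximation von Mannigfaltigkeiten}, Math. Z. 41 (1936).
\bibitem{Sh} D. Shepard, \emph{A two-dimensional interpolation function for irregularly-spaced data}, Proc. 23rd ACM National Conference (1968).
\bibitem{Si83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Si95} L. Simon, \emph{Rectifiability of the singular set of energy minimizing maps}, Calc. Var. Partial Differential Equations 3 (1995).
\bibitem{Si96} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.
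\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem{Wh} B. White, \emph{Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. 26 (1992).
\bibitem{Wi} E. Witten, \emph{Superconducting strings}, Nuclear Phys. B 249 (1985).
\end{thebibliography}
\end{document}
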